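# Nonsmoothable components of the Hilbert scheme of points on a threefold are nonreduced

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every smooth point of the Hilbert scheme of points on a smooth threefold is smoothable, in every characteristic. Equivalently, every component other than the smoothable one is generically nonreduced. In particular $\mathrm{Hilb}_d(\mathbb A^3)$ is nonreduced for all $d\ge 78$, which settles the question of reducedness in the last open dimension. The same theorem holds for Quot schemes on threefolds, for triples of commuting matrices, and for nested Hilbert schemes on surfaces. In characteristic zero we determine the order of growth of the generic tangent excess on the largest components. It follows that the Behrend function of $\mathrm{Hilb}_d(\mathbb C^3)$ takes exponentially large values.

## 1. Introduction

Let $k$ be an algebraically closed field. The *smoothable component* of a Hilbert scheme of $d$ points is the closure of the locus of $d$ distinct points. For an irreducible component $W$ of a $k$-scheme $H$ of finite type, put
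$$e(W)=\dim T_pH-\dim W\qquad\text{for general }p\in W .$$
Thus $H$ is generically reduced along $W$ if and only if $e(W)=0$.

### Previous results

Fogarty [Fo] proved that $\mathrm{Hilb}_d(\mathbb A^2)$ is smooth and irreducible, and asked whether Hilbert schemes of points are reduced in higher dimension. The marked schemes of Bertone, Cioffi and Roggero [BCR] give explicit equations for open charts of Hilbert schemes. In those terms, the question is whether the equations generate radical ideals.

Jelisiejew [J1] found the first nonreduced examples, in high dimension. Szachniewicz [Sz] showed that $\mathrm{Hilb}_{13}(\mathbb A^6)$ is nonreduced. Jelisiejew [J2] found generically nonreduced components of $\mathrm{Hilb}_d(\mathbb A^4)$ for $d\ge21$.

Dimension three remained open, and is Problem I of the survey [J3]. Iarrobino [I1, I2] showed by a dimension count that $\mathrm{Hilb}_d(\mathbb A^3)$ is reducible for $d\ge78$, but no nonsmoothable component has been described. Jelisiejew, Ramkumar and Sammartano [JRS, §1] state the stronger expectation that the smoothable component is the only generically reduced one; see also [Ši, §1]. On the enumerative side, Jelisiejew, Kool and Schmiermann [JKS] showed that the Behrend function of $\mathrm{Hilb}_d(\mathbb C^3)$ takes both values $\pm1$ for $d\geq24$.

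### New results

We prove the stronger expectation. Let $C_n(d)$ be the scheme of $n$-tuples of commuting $d\times d$ matrices, defined by the entries of the commutators. Its smoothable (or principal) component is the closure of the simultaneously diagonalizable tuples. For a Quot scheme, the smoothable component is the closure of the locus of quotients supported at $d$ distinct points.

**Theorem A.** *Let $\mathcal X$ be a smooth connected quasi-projective threefold over $k$, of any characteristic. In each of the schemes*
$$\mathrm{Hilb}_d(\mathcal X),\qquad \mathrm{Quot}_d(\mathcal O_{\mathcal X}^{\oplus r}),\qquad C_3(d),$$
*the smoothable component is the only generically reduced component. Equivalently, every smooth point is smoothable. In particular, $\mathrm{Hilb}_d(\mathcal X)$ has a generically nonreduced component for every $d\ge78$.*

In characteristic zero $C_3(d)$ is reducible for $d\ge29$ (see [J3, §2.1]), so it is nonreduced for these $d$. We also deduce that $(x,y,z)^s$ is a nonreduced point of the Hilbert scheme for all $s\ge8$, and that $k$ is the only rigid finite local algebra of embedding dimension at most three.

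The next theorem measures the nonreducedness.

**Theorem B.** *Let $\operatorname{char}k=0$, and let $W$ be a component of $\mathrm{Hilb}_d(\mathbb A^3)$ with $\dim W\ge ad$, where $a\ge6$. Then*
$$e(W)\ \ge\ \frac{(a-6)^6}{1536\,d^{2/3}}-2 .$$
*Consequently there is $c>0$ such that, for all large $d$, every component of maximal dimension has $e(W)\ge c\,d^{4/3}$. Over $\mathbb C$, the Behrend function has absolute value at least $2^{c\,d^{4/3}}$ at a general point of such a component.*

The exponent $4/3$ in the bound for $e(W)$ is optimal, since all tangent spaces of $\mathrm{Hilb}_d(\mathbb A^3)$ have dimension $O(d^{4/3})$ [RS].

**Theorem C.** *In any characteristic, the smoothable component is the only generically reduced component of a nested Hilbert scheme of points on a smooth connected quasi-projective surface. The same holds for the scheme of commuting pairs in a parabolic subalgebra of $\mathfrak{gl}_d$.*

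For these nested schemes, generically nonreduced components were known for certain flags with at least five members, the smallest being a single point [GGGL]. That paper also shows that $\mathrm{Hilb}^{(454,491,527,565)}(\mathbb C^2)$ is reducible. By Theorem C it is nonreduced.

We do not describe a nonsmoothable component, nor do we find the least $d$ for which $\mathrm{Hilb}_d(\mathbb A^3)$ is nonreduced.

### The method

For a finite-dimensional $k[x,y,z]$-module $F$, the kernel and cokernel of $z$ are modules on the plane. Their first-order deformations form symplectic vector spaces. We show that the first-order deformations of $F$ preserving the rank of $z$ map onto a Lagrangian subspace of the sum of these spaces. On the other hand, a reduced family of planar modules supported at the origin moves in strictly fewer than half of the available directions. The difference forces extra tangent vectors.

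The symplectic form is Mukai's [Mu]. Lemma 2.1 is the linear form of the familiar fact that Hecke correspondences are Lagrangian (compare [Na]). Proposition 2.2 is an analogue of Tyurin's observation that restriction to an anticanonical divisor is Lagrangian (see [DT]). The count of nilpotent pairs in Lemma 3.1 follows [Ba].

**Notation.** Put $R=k[x,y]$, $S=k[x,y,z]$ and $\mathfrak m=(x,y,z)$. We identify points $(X,Y)$ of $C_2(n)$ and $(X,Y,Z)$ of $C_3(d)$ with modules over $R$ and $S$. We write $k[\varepsilon]$ for the dual numbers.

## 2. A Lagrangian property of plane sections

Let $V$ be a finite-dimensional vector space with commuting operators $\partial_1,\partial_2$. Write $H^i(V)$ for the cohomology of the Koszul complex
$$V\longrightarrow V^2\longrightarrow V,\qquad v\mapsto(\partial_1v,\partial_2v),\qquad (a,b)\mapsto\partial_1b-\partial_2a .$$
Give $V^*$ the operators $-\partial_i^{\,t}$. Its Koszul complex is dual to that of $V$, so $H^i(V^*)=H^{2-i}(V)^*$. For $i=1$ the pairing is $\langle a,b'\rangle-\langle b,a'\rangle$.

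For a finite-dimensional $R$-module $M$, take $V=\operatorname{End}_k(M)$ with the operators $\operatorname{ad}X,\operatorname{ad}Y$, and put
$$\Sigma(M)=H^1(\operatorname{End}_kM),\qquad h(M)=\dim\operatorname{End}_R(M).$$
A pair $(a,b)$ is a cocycle exactly when $X+\varepsilon a$ and $Y+\varepsilon b$ commute. So $\Sigma(M)$ classifies first-order deformations of $M$, up to isomorphisms reducing to the identity.

The trace form identifies $V$ with $V^*$. Hence
$$\omega\big((a,b),(a',b')\big)=\operatorname{tr}(ab'-ba')$$
is a nondegenerate alternating form on $\Sigma(M)$. Both $H^0(V)$ and $H^2(V)$ have dimension $h(M)$, and the Euler characteristic is zero. Therefore
$$\dim\Sigma(M)=2h(M).$$
We write $\Sigma(M)^-$ for the same space with the form $-\omega$.

**Lemma 2.1.** *Let $0=M_0\subset\dots\subset M_r=M$ be a flag of submodules, with quotients $G_i=M_i/M_{i-1}$. The first-order deformations of the flag map onto a Lagrangian subspace of*
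$$\Sigma(M)^-\oplus\Sigma(G_1)\oplus\dots\oplus\Sigma(G_r).$$

*Proof.* Let $\mathfrak p\subset\operatorname{End}_kM$ be the stabilizer of the flag. In an adapted basis, deformations of the flag are the cocycles with values in $\mathfrak p$.

Give $E=\operatorname{End}_kM\oplus\bigoplus_i\operatorname{End}_kG_i$ the nondegenerate symmetric form $-\operatorname{tr}_M(uv)+\sum_i\operatorname{tr}_{G_i}(u_iv_i)$. The natural map embeds $\mathfrak p$ in $E$, and the form vanishes on $\mathfrak p\times\mathfrak p$. Since $\dim\mathfrak p=\frac12\dim E$, we get an exact sequence
$$0\to\mathfrak p\to E\to\mathfrak p^*\to0$$
compatible with the two operators. Hence
$$H^1(\mathfrak p)\xrightarrow{\ \iota\ }H^1(E)\longrightarrow H^1(\mathfrak p^*)=H^1(\mathfrak p)^*$$
is exact. The second arrow is the adjoint of $\iota$ for the symplectic form on $H^1(E)$. So $\operatorname{im}\iota=(\operatorname{im}\iota)^\perp$. ∎

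We also use linear symplectic reduction: if $L$ is Lagrangian and $D$ is isotropic, then the image of $L\cap D^\perp$ in $D^\perp/D$ is Lagrangian. Indeed,
$$\big((L\cap D^\perp)+D\big)^\perp=(L+D)\cap D^\perp=(L\cap D^\perp)+D .$$

Now let $F=(X,Y,Z)\in C_3(d)$, and consider the $R$-modules
$$K=\ker(z\colon F\to F),\qquad Q=F/zF .$$
They have the same dimension $N$. Let $T=T_FC_3(d)$, and let
$$T^z=\{(a,b,c)\in T:\ c(K)\subset zF\}.$$
This is the tangent space to the locally closed subscheme of $C_3(d)$ on which $\operatorname{coker}Z$ is locally free of rank $N$. On that subscheme the kernel, image and cokernel of $Z$ are vector bundles whose formation commutes with base change. Trivializing the kernel and cokernel near $F$ gives two morphisms to $C_2(N)$. Their differentials induce a linear map
$$\rho\colon T^z\longrightarrow\Sigma(K)\oplus\Sigma(Q)^- .$$
It sends a deformation of $F$ to the classes of the kernel and cokernel of $Z+\varepsilon c$.

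**Proposition 2.2.** *The image of $\rho$ is Lagrangian. In particular, $\dim\rho(T^z)=h(K)+h(Q)$.*

*Proof.* Put $B=zF$, and regard $F$ as an $R$-module. Apply Lemma 2.1 to
$$0\to K\to F\xrightarrow{z}B\to0\qquad\text{and}\qquad0\to B\to F\to Q\to0 .$$
Reversing the sign of the form in the second case, we obtain Lagrangian subspaces
$$L_1\subset\Sigma(K)\oplus\Sigma(B)\oplus\Sigma(F)^-,\qquad L_2\subset\Sigma(Q)^-\oplus\Sigma(B)^-\oplus\Sigma(F).$$
In the sum of the two ambient spaces, the diagonal copy $D$ of $\Sigma(B)\oplus\Sigma(F)$ is isotropic, and $D^\perp/D=\Sigma(K)\oplus\Sigma(Q)^-$. Reducing $L_1\oplus L_2$ shows that
$$\Lambda=\{(\kappa,q):\ (\kappa,\beta,\phi)\in L_1\text{ and }(q,\beta,\phi)\in L_2\text{ for some }\beta,\phi\}$$
is Lagrangian. An element of $T^z$ deforms both exact sequences, so $\rho(T^z)\subset\Lambda$.

Conversely, an element of $\Lambda$ comes from deformations
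$$0\to K_\varepsilon\to F_\varepsilon\to B_\varepsilon\to0,\qquad 0\to B'_\varepsilon\to F'_\varepsilon\to Q_\varepsilon\to0$$
for which there are $R[\varepsilon]$-linear isomorphisms $B_\varepsilon\cong B'_\varepsilon$ and $F'_\varepsilon\cong F_\varepsilon$ reducing to the identity. The composite
$$F_\varepsilon\twoheadrightarrow B_\varepsilon\cong B'_\varepsilon\hookrightarrow F'_\varepsilon\cong F_\varepsilon$$
is $R[\varepsilon]$-linear and reduces to $Z$. It therefore makes $F_\varepsilon$ a deformation of the $S$-module $F$. Its kernel is $K_\varepsilon$ and its cokernel is $Q_\varepsilon$. This gives an element of $T^z$ with the required image. ∎

## 3. Reduced families of nilpotent pairs

Let $M$ be a finite-dimensional $R$-module on which $x$ and $y$ are nilpotent. Let $n_i$ be the number of Jordan blocks of $Y$ of size $i$, and put
$$\mu(M)=\sum_in_i,\qquad\sigma(M)=\sum_in_i^2 .$$
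Thus $\mu(M)=\dim\ker Y=\dim M/yM$. The centralizer $\mathfrak c(Y)=\operatorname{End}_{k[y]}(M)$ satisfies
$$\mathfrak c(Y)/\operatorname{rad}\mathfrak c(Y)\cong\prod_i\operatorname{Mat}_{n_i}(k),\tag{1}$$
where $\operatorname{rad}$ is the Jacobson radical.

**Lemma 3.1.** *Let $V$ be a reduced irreducible variety, and let $f\colon V\to C_2(n)$ be a morphism whose values are nilpotent pairs. For general $v\in V$ and $M=f(v)$, the induced map $T_vV\to\Sigma(M)$ has rank at most $h(M)-\mu(M)$.*

*If $X\in\operatorname{rad}\mathfrak c(Y)$ for general $v$, the rank is at most $h(M)-\sigma(M)$.*

*Proof.* Shrink $V$ so that $Y$ stays in one conjugacy class $O$. We have $\dim O+\dim\mathfrak c(Y)=n^2$. By (1), the nilpotent elements of $\mathfrak c(Y)$ form the preimage of a product of nilpotent cones, and so have codimension $\sum n_i$. The radical has codimension $\sum n_i^2$.

Let $V'$ be the closure of $\mathrm{GL}_n\cdot f(V)$, with its reduced structure. It is irreducible, and the count above gives
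$$\dim V'\le n^2-\mu(M),\qquad\text{respectively}\qquad\dim V'\le n^2-\sigma(M).$$

Since $V$ is reduced, $f$ factors through $V'$. The smooth locus of $V'$ is open, dense and $\mathrm{GL}_n$-stable, so it meets $f(V)$. Hence for general $v$ the image of $df_v$ lies in the space $T_{f(v)}V'$, of dimension $\dim V'$. This space contains all the coboundaries, which form a subspace of dimension $n^2-h(M)$. Dividing by them gives both bounds. ∎

The next lemma is needed only for Theorem B.

**Lemma 3.2.** *Let $\operatorname{char}k=0$, and let $X,Y$ be commuting nilpotent matrices. If $\operatorname{rank}(Y+tX)^j\le\operatorname{rank}Y^j$ for all $t\in k$ and all $j$, then $X\in\operatorname{rad}\mathfrak c(Y)$.*

*Proof.* By semicontinuity, equality of ranks holds for $t$ in an open neighbourhood of $0$. For these $t$ the matrix $Y+tX$ is conjugate to $Y$. So $X$ is tangent to the orbit of $Y$, that is, $X=[Y,u]$ for some $u$.

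It follows that $\operatorname{tr}(Xc)=0$ for all $c\in\mathfrak c(Y)$. Since $X\in\mathfrak c(Y)$, all positive powers of $Xc$ have trace zero. Thus $Xc$ is nilpotent for every $c\in\mathfrak c(Y)$, and $X$ lies in the radical. ∎

## 4. Proof of Theorem A

### Commuting triples

A component is *elementary* if each module it parametrizes is supported at a single point. We recall the standard reduction to this case.

**Lemma 4.1.** *Let $W$ be a component of $C_3(d)$. There are elementary components $W_i$ of $C_3(d_i)$, with $\sum d_i=d$, such that a general module in $W$ is a direct sum of general modules in the $W_i$ with distinct supports. Moreover,*
$$e(W)=\sum_ie(W_i),\qquad\dim W-d^2=\sum_i(\dim W_i-d_i^2).$$

*Proof.* The number of points in the support is lower semicontinuous. So we can choose $F\in W$ lying on no other component and having the largest number of support points that occurs on $W$. After a change of basis, write $F=\bigoplus F_i$ according to support. Choose a component $W_i$ through each $F_i$.

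Consider the map
$$\Phi\colon\mathrm{GL}_d\times\prod_iC_3(d_i)\to C_3(d),\qquad(g,(F_i'))\mapsto g\Big(\bigoplus_iF_i'\Big)g^{-1}.$$
Where the supports are pairwise disjoint, $\Phi$ is smooth of relative dimension $\sum d_i^2$. Indeed, a deformation over an Artinian local ring decomposes uniquely by support, and lifting it through $\Phi$ amounts to choosing bases of the summands.

Hence $\mathrm{GL}_d\times\prod W_i$ dominates a component through $F$, which must be $W$. By the maximality in the choice of $F$, each $W_i$ is elementary. The two formulas follow from smoothness. ∎

Let $W$ be an elementary component of $C_3(d)$, and let $W_0\subset W$ be the set of nilpotent triples, with its reduced structure. Connected groups preserve components, so $W$ is stable under translations and $W_0$ is stable under $\mathrm{GL}_3$.

The translation map $W_0\times\mathbb A^3\to W$ is bijective. It is finite, because the translation vector consists of eigenvalues. So $W_0$ is irreducible of dimension $\dim W-3$. For general $F\in W_0$ we therefore have
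$$\dim T_FC_3(d)-\dim T_FW_0=e(W)+3.\tag{2}$$

**Proposition 4.2.** *For general $F\in W_0$, with $K=\ker z$ and $Q=F/zF$,*
$$e(W)+3\ \ge\ \mu(K)+\mu(Q)\ =\ \dim\big(0:_F(y,z)\big)+\dim F/(y,z)F .$$
*In characteristic zero, $e(W)+3\ge\sigma(K)+\sigma(Q)$.*

*Proof.* Choose a smooth dense open subset $V\subset W_0$ on which $Z$ has constant rank. As $V$ is reduced, the kernel and cokernel of $Z$ are vector bundles on $V$, and we may assume they are trivial. In particular $T'=T_FV$ is contained in $T^z$.

Apply Lemma 3.1 to the family of kernels and to the family of cokernels. For general $F$ this gives
$$\dim\rho(T')\le h(K)-\mu(K)+h(Q)-\mu(Q).$$
By (2) and Proposition 2.2,
$$e(W)+3=\dim T/T'\ \ge\ \dim\rho(T^z)-\dim\rho(T')\ \ge\ \mu(K)+\mu(Q).$$

Now let $\operatorname{char}k=0$. Consider the open subset of $W_0$ where $Z$ has maximal rank. The ranks of the powers of $y$ on $K$ and on $Q$ are lower semicontinuous there, so they are maximal at a general $F$. This open subset contains $(X,Y+tX,Z)$ for every $t$. Hence Lemma 3.2 applies to $K$ and to $Q$, and we may use the second bound of Lemma 3.1. ∎

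Suppose that $W$ is elementary and $e(W)=0$. Then $\mu(K)+\mu(Q)\le3$ for general $F\in W_0$. Both numbers are positive, so one of them equals $1$.

If $\mu(Q)=1$, then $F$ is cyclic over $k[y,z]$ by Nakayama's lemma. Hence $X=p(Y,Z)$ for a polynomial $p$. By the Motzkin–Taussky theorem [MT], simultaneously diagonalizable pairs are dense in $C_2(d)$. The morphism $(Y',Z')\mapsto(p(Y',Z'),Y',Z')$ sends them to simultaneously diagonalizable triples, so $F$ is smoothable. If $\mu(K)=1$, the same argument applies to the transposed triple, and again $F$ is smoothable.

Thus $W$ is the smoothable component. Since it is elementary, $d=1$.

Now let $W$ be any component with $e(W)=0$. In Lemma 4.1 every $e(W_i)$ vanishes, so every $d_i$ equals $1$, and $W$ is the smoothable component. Conversely, that component has $e=0$ by the same lemma, since $C_3(1)=\mathbb A^3$. This proves Theorem A for $C_3(d)$.

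### Hilbert and Quot schemes

Let $U\subset C_3(d)\times(k^d)^r$ be the open subscheme where the $r$ vectors generate the module. Then $U\to\mathrm{Quot}_d(\mathcal O_{\mathbb A^3}^{\oplus r})$ is a principal $\mathrm{GL}_d$-bundle [JŠ, Proposition 3.7], and $U\to C_3(d)$ is smooth. So the components of the Quot scheme correspond to those components of $C_3(d)$ that contain an $r$-generated module. This correspondence preserves $e$ and matches the smoothable components. For $r=1$ it lowers dimensions by $d^2-d$. This proves the statement for $\mathcal X=\mathbb A^3$.

For general $\mathcal X$, identify the formal neighbourhood of a finite support with that of finitely many points in $\mathbb A^3$. This identifies the completed local rings of the two Quot schemes, together with their universal families. Smoothness and smoothability are both preserved, so every smooth point is smoothable on $\mathcal X$ too. A generically reduced component has a dense set of smooth points, and hence is the smoothable one.

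### The bound $d\ge78$

We recall Iarrobino's example [I2, Example 4.3] in a form valid in every characteristic.

Choose an ideal $J$ with $\mathfrak m^8\subset J\subset\mathfrak m^7$ and $\dim\mathfrak m^7/J=5$. It has colength $89$ and depends on $5\cdot31=155$ parameters. The space $((J:\mathfrak m)\cap\mathfrak m^6)/J$ has dimension at least $(28-3\cdot5)+5=18$. In it choose an $11$-dimensional subspace $I/J$ meeting $\mathfrak m^7/J$ trivially. This gives at least $11\cdot7=77$ further parameters.

Then $I$ is an ideal of colength $78$, and it determines $J=I\cap\mathfrak m^7$. With translations we get a family of dimension at least $235>3\cdot78$. Adding distinct points gives a family of dimension greater than $3d$ for each $d\ge78$. Since the smoothable component has dimension $3d$, nonsmoothable subschemes of length $d$ exist in $\mathbb A^3$, and hence in $\mathcal X$. This completes the proof of Theorem A. ∎

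### Two consequences

**Corollary 4.3.** *For $s\ge8$ and $d=\binom{s+2}{3}$, the local ring of $\mathrm{Hilb}_d(\mathbb A^3)$ at $\mathfrak m^s$ is nonreduced.*

*Proof.* The ideals $I$ above contain $\mathfrak m^8$, so $S_{\le s-1}\to S/I$ is surjective. Take a general member of an irreducible family of dimension at least $235$ as above, and add $d-78$ general points. The resulting scheme $\Gamma$ lies on a component $W$ of dimension greater than $3d$. Each added point imposes a new condition on $S_{\le s-1}$, so $S_{\le s-1}\to\mathcal O_\Gamma$ is bijective.

The ideal of top-degree forms of $\Gamma$ is therefore $\mathfrak m^s$. It is a limit of dilations of $\Gamma$, so it lies on $W$. The local ring at $\mathfrak m^s$ localizes to the local ring at the generic point of $W$, which is nonreduced. ∎

For a monomial ideal $\mathfrak j\subset S$ of finite colength and large $m$, the marked scheme $\mathrm{Mf}_{\mathcal P(\mathfrak j),m}=\operatorname{Spec}k[C]/\mathfrak U$ is an open neighbourhood of $\mathfrak j$ in the Hilbert scheme [BCR, §6]. So in three variables $\mathfrak U$ is prime whenever it is radical, and it is not radical for $\mathfrak j=\mathfrak m^s$ with $s\ge8$.

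**Corollary 4.4.** *A finite local $k$-algebra $A$ of embedding dimension at most three with $T^1(A)=0$ is equal to $k$.*

*Proof.* Write $A=S/I$ and $d=\dim_kA$. All infinitesimal deformations of $A$ are trivial, so $I$ is a smooth point of the Hilbert scheme. By Theorem A, $\dim\operatorname{Hom}_S(I,A)=3d$. The exact sequence
$$0\to\operatorname{Der}_k(A)\to A^3\to\operatorname{Hom}_S(I,A)\to T^1(A)=0$$
gives $\operatorname{Der}_k(A)=0$. But if $A\ne k$, any nonzero linear map $\mathfrak m_A/\mathfrak m_A^2\to\operatorname{soc}A$ defines a nonzero derivation. ∎

## 5. Proof of Theorem B

Let $\operatorname{char}k=0$. First let $W$ be an elementary component of $\mathrm{Hilb}_d(\mathbb A^3)$, and let $W_0\subset W$ be the locus supported at the origin. For general $I\in W_0$, put
$$A=S/I,\qquad K=(0:_Az),\qquad N=\dim K,\qquad\mu=\mu(K).$$
Proposition 4.2 gives
$$e(W)\ge\sigma(K)-2.\tag{3}$$
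At least $\mu/2$ of the Jordan blocks of $y$ on $K$ have size at most $2N/\mu$. By the Cauchy–Schwarz inequality,
$$\sigma(K)\ge\frac{(\mu/2)^2}{2N/\mu}=\frac{\mu^3}{8N}.\tag{4}$$
It remains to bound $N$ from above and $\mu$ from below.

Let $J_i\subset R$ be the image of $(I:z^i)$ modulo $z$, and let $K_i=K\cap z^iA$. The isomorphism $S/(I:z^i)\cong z^iA$ gives
$$K_i\cong(I:z^{i+1})/(I:z^i),\qquad R/J_i\cong z^iA/z^{i+1}A,\qquad J_{i+1}/J_i\cong K_i/K_{i+1}.$$
Put $N_i=\dim R/J_i=\dim K_i$. Then $N_0=N$ and $\sum N_i=d$.

We use the following consequence of the Hilbert–Burch theorem: an ideal of finite colength and order $s$ in $k[[x,y]]$ needs at most $s+1$ generators.

**Lemma 5.1.** $N\le3d^{2/3}$.

*Proof.* At a general point of $W_0$ the ranks of the powers of $z$ are maximal. Since $W_0$ is $\mathrm{GL}_3$-stable, Lemma 3.2 shows that $x$ and $y$ lie in the radical of $\operatorname{End}_{k[z]}(A)$.

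The quotient $K_i/K_{i+1}$ is the multiplicity space of the Jordan blocks of $z$ of size $i+1$. It is simple or zero as a module over $\operatorname{End}_{k[z]}(A)$, so the radical kills it. Hence $(x,y)J_{i+1}\subset J_i$.

Let $s\ge1$ be the order of $J_0$, so that $s(s+1)/2\le N$. Each $J_{i+1}$ has order at most $s$. Therefore
$$N_i-N_{i+1}\le\dim J_{i+1}/(x,y)J_{i+1}\le s+1\le2\sqrt N .$$
It follows that
$$d\ge\sum_{i\ge0}\max\big(N-2i\sqrt N,\,0\big)\ge N^{3/2}/4 .$$
Thus $N\le(4d)^{2/3}\le3d^{2/3}$. ∎

**Lemma 5.2.** $\dim W\le(2\sqrt\mu+6)\,d$.

*Proof.* Work on a dense open subset of $W_0$ where $\mu$ and all the $N_i$ are constant. There the ideals $(I:z^i)$ and $J_i$ vary in flat families. We count parameters by descending induction on $i$, starting from $(I:z^d)=S$.

Fix $I'=(I:z^{i+1})$. The ideal $J_i$ varies in $\mathrm{Hilb}_{N_i}(\mathbb A^2)$, which has dimension $2N_i$. Fix $J_i$ as well. The ideal $I''=(I:z^i)$ satisfies $zI'\subset I''\subset I'$ and $I''\cap zS=zI'$. So $I''/zI'$ is the image of an $R$-linear section, over $J_i\subset J_{i+1}$, of the surjection
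$$I'/zI'\longrightarrow J_{i+1}.$$
The kernel of this surjection is $z(I':z)/zI'\cong K_{i+1}$. The sections therefore form an affine space over $\operatorname{Hom}_R(J_i,K_{i+1})$. Hence
$$\dim W_0\le\sum_i\big(2N_i+\dim\operatorname{Hom}_R(J_i,K_{i+1})\big).\tag{5}$$

To bound a term of (5), write $J=J_i$ and $n=N_i$. Filter $J$ by the submodules $J\cap y^jR$ for $0\le j\le t$. Each of the $t$ successive quotients is a nonzero submodule of $y^jR/y^{j+1}R\cong k[x]$, and so is isomorphic to $R/(y)$. Its space of homomorphisms to $K_{i+1}\subset K$ has dimension at most $\mu$.

The last submodule is isomorphic to $(J:y^t)$. The order of this ideal is at most
$$\dim R/\big((J:y^t)+(y)\big)=\dim\,y^t(R/J)\big/y^{t+1}(R/J)\le\frac n{t+1}.$$
So at the origin it needs at most $n/(t+1)+1$ generators. Since $\dim K_{i+1}\le n$, the choice $t=\lfloor n/\sqrt\mu\rfloor$ gives
$$\dim\operatorname{Hom}_R(J,K_{i+1})\le t\mu+\Big(\frac n{t+1}+1\Big)n\le(2\sqrt\mu+1)\,n .$$
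By (5), $\dim W=\dim W_0+3\le(2\sqrt\mu+3)d+3\le(2\sqrt\mu+6)d$. ∎

If $\dim W\ge ad$ with $a\ge6$, Lemma 5.2 gives $\mu\ge(a-6)^2/4$. Together with (3), (4) and Lemma 5.1, this yields
$$e(W)\ge\frac{(a-6)^6}{64\cdot8\cdot3\,d^{2/3}}-2,$$
which is the stated inequality for elementary $W$.

For an arbitrary component, Lemma 4.1 gives elementary components $W_i\subset\mathrm{Hilb}_{d_i}(\mathbb A^3)$ with $\dim W=\sum\dim W_i$ and $e(W)=\sum e(W_i)$. Some $W_i$ has $\dim W_i\ge ad_i$. Since $d_i\le d$, the inequality for $W_i$ implies the inequality for $W$.

Next, $\dim\mathrm{Hilb}_d(\mathbb A^3)\ge\gamma d^{4/3}$ for a constant $\gamma>0$ and all large $d$ [I1]. Indeed, take the largest $s$ with $\dim S/\mathfrak m^{s+1}\le d$, use the Grassmannian of middle-dimensional subspaces of $\mathfrak m^s/\mathfrak m^{s+1}$, and add distinct points. Taking $a=\gamma d^{1/3}$ gives $e(W)\ge c\,d^{4/3}$ for components of maximal dimension.

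The last assertion of Theorem B follows from the next lemma.

**Lemma 5.3.** *At a general point $p$ of a component $W$ of $\mathrm{Hilb}_d(\mathbb C^3)$, the Behrend function satisfies $(-1)^{\dim W}\nu(p)\ge2^{e(W)}$.*

*Proof.* The Hilbert scheme is the critical scheme of a regular function $f$ on a smooth variety $\mathcal U$ [BBS]. By [Be, §1.2],
$$\nu(p)=(-1)^{\dim\mathcal U}\big(1-\chi(\mathrm{MF}_p)\big),$$
where $\mathrm{MF}_p$ is the Milnor fibre of $f$ at $p$.

Near a general $p$, the variety $W$ is a stratum of a Whitney–Thom stratification for $f$. The restriction $g$ of $f$ to a slice transverse to $W$ then has an isolated critical point, and its Milnor fibre is homotopy equivalent to $\mathrm{MF}_p$. So $(-1)^{\dim W}\nu(p)$ is the Milnor number of $g$.

The Hessian of $f$ at $p$ has kernel $T_p\mathrm{Hilb}_d(\mathbb C^3)$, which contains $T_pW$. Hence the Hessian of $g$ has corank $e=e(W)$. By the splitting lemma, the Milnor algebra of $g$ is the quotient of $\mathbb C\{u_1,\dots,u_e\}$ by a regular sequence of $e$ elements of order at least two. Its length is at least $2^e$. ∎

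## 6. Proof of Theorem C

Let $P\subset\mathrm{GL}_d$ be the stabilizer of a flag with $r$ nonzero successive quotients. Let $\mathfrak p$ be its Lie algebra and $C_2(\mathfrak p)$ the scheme of commuting pairs in $\mathfrak p$. A point of $C_2(\mathfrak p)$ is an $R$-module $M$ with a flag of submodules, with quotients $G_1,\dots,G_r$.

The locus where $X$ has distinct eigenvalues is a vector bundle over an open subset of $\mathfrak p$, since $Y$ is then a polynomial in $X$. Its closure is the smoothable component. It contains every point with $d$ distinct support points, as one sees by replacing $X$ with $X+tY$.

Decomposition by support respects flags of submodules. So the proof of Lemma 4.1 applies with $P$ in place of $\mathrm{GL}_d$, using bases adapted to the induced flags on the summands. It expresses $e(W)$ as a sum over elementary components. It therefore suffices to show that an elementary component $W$ with $d>1$ has $e(W)>0$.

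For such a component $r\ge2$, because $C_2(d)$ is irreducible [MT] and is not elementary when $d>1$. As in §4, the nilpotent locus $W_0\subset W$ is irreducible of dimension $\dim W-2$. At a general point of $W_0$, consider the map
$$TC_2(\mathfrak p)\longrightarrow\Sigma(M)\oplus\bigoplus_i\Sigma(G_i).$$
By Lemma 2.1 its image has dimension $h(M)+\sum h(G_i)$. By Lemma 3.1 the image of $TW_0$ has dimension at most $h(M)-\mu(M)+\sum\big(h(G_i)-\mu(G_i)\big)$. Hence
$$e(W)+2\ \ge\ \mu(M)+\sum_i\mu(G_i)\ \ge\ r+1\ \ge\ 3 .$$
This proves the theorem for $C_2(\mathfrak p)$.

A nest $\Gamma_1\subset\dots\subset\Gamma_r$ in $\mathbb A^2$ is the cyclic module $\mathcal O_{\Gamma_r}$ with its generator and a flag of submodules. So the open subscheme of $C_2(\mathfrak p)\times k^d$ where the vector is cyclic is a principal $P$-bundle over the nested Hilbert scheme (see [BE]). The result transfers to that scheme, and then to any smooth surface, exactly as in §4. ∎
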